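# One localized actuator stabilizes the 3D Navier–Stokes equations to any bounded trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barbu, Rodrigues and Shirikyan locally stabilized the 3D Navier–Stokes system to a smooth non-stationary solution using sufficiently many localized actuators. Their number depends on the viscosity, the size of the solution and the decay rate. We show that one actuator suffices, and that it can be chosen to depend only on the control region. A nonlinear sampled feedback law then gives local convergence, faster than every exponential, to any bounded reference solution. The transient estimate is Hölder of every exponent below 1/2, and this threshold is optimal. We also extend the original linear feedback theorem to merely bounded reference solutions and to Leray–Hopf solutions with $L^2$-small initial error.

## 1. Introduction

### 1.1. Setting

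Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary, and let $\omega\subset\Omega$ be open and nonempty. Consider

$$u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=h+\zeta,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,$$

where the control $\zeta$ is supported in $\omega$. Let $H$ and $V$ be the closures of the divergence-free test fields in $L^2$ and $H^1$. Let $\Pi$ be the Leray projection and $A=-\Pi\Delta$. We write $\|\cdot\|$ for the $L^2$ norm and $Dq=\frac12(\nabla q+\nabla q^T)$.

A *reference solution of size $R$* is a weak solution $\hat u$ with $\zeta=0$ and $\|\hat u\|_{L^\infty((0,\infty)\times\Omega)}\le R$. The error $v=u-\hat u$ satisfies

$$v'+\mathcal L(t)v+B(v)=\Pi\zeta,\qquad v(0)=v_0,\tag{1}$$

where, for $q\in V$,

$$\langle \mathcal Lv,q\rangle=\nu(\nabla v,\nabla q)-2\int_\Omega v\cdot(Dq)\hat u,\qquad \langle B(v),q\rangle=-\int_\Omega v\otimes v:Dq .$$

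A *weak solution* of (1) means a Leray–Hopf solution. Thus $v$ is weakly continuous in $H$, belongs to $L^2_{\rm loc}([0,\infty);V)$, solves (1), and satisfies

$$\tfrac12\|v(t)\|^2+\int_s^t\langle\mathcal Lv,v\rangle\le\tfrac12\|v(s)\|^2+\int_s^t(\zeta,v),\qquad t\ge s,$$

for almost every $s$ and every integer $s\ge0$. For the feedback laws below, such solutions are obtained by the Galerkin method on successive unit intervals [T].

### 1.2. Previous results

The main theorem of Barbu, Rodrigues and Shirikyan [BRS] assumes that $\hat u,\nabla\hat u,\hat u_t,\nabla\hat u_t$ are bounded by $R$. For each $\lambda>0$ it gives $M=M(R,\lambda,\nu,\omega,\Omega)$ smooth actuators in $\omega$ and a linear feedback such that $\|v(t)\|_V\le Ce^{-\lambda t}\|v_0\|_V$ for small $\|v_0\|_V$. The authors remark that boundedness of $\hat u$ and a uniform local $L^2$ bound on $\hat u_t$ would suffice. At the end of their Section 3 they ask whether $M$ can be reduced using more information about $\hat u$.

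Later results on non-stationary targets include:

- boundary feedback [Ro];
- receding horizon control with indicator actuators, for strong solutions in 3D [Az] and weak solutions in 2D [AFS];
- feedback with actuators spread over the domain, under slip boundary conditions [RS, PR].

All of these require sufficiently many actuators, depending on the data.

For stationary targets, the number needed by linear feedback is governed by eigenvalue multiplicities [BT, BaT]. Accordingly, one forcing profile can be used in planar domains with simple Stokes spectrum [BH]. Quantitative rapid stabilization to planar steady states is proved in [XXZ].

Agrachev [Ag] asked whether a finite-dimensional localized control space independent of $\nu$ can give approximate controllability. See [NR], and [Ri] for the Boussinesq system. Theorem 1 below settles the analogous question for local stabilization. It makes no claim about global controllability.

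### 1.3. New results

Constants may depend on $\Omega,\omega,\nu,R$ and on their subscripts, but not otherwise on $\hat u$.

**Theorem 1 (one actuator).** *There is a divergence-free field $\varphi\in C^{1/5}(\Omega;\mathbb R^3)$, compactly supported in $\omega$ and depending only on $\omega$, with the following property.*

*For all $\nu,R>0$ there is $\varepsilon_0>0$ such that, for every reference solution of size $R$, there are continuous maps*

$$\mathcal K_k:\{y\in H:\|y\|\le\varepsilon_0\}\to C^\infty([0,1];\mathbb R),\qquad k=0,1,\dots,$$

*with values in $C_c^\infty(0,1)$ and $\mathcal K_k(0)=0$, for which the following holds. If $\|v_0\|\le\varepsilon_0$, then system (1) with*

$$\zeta(t,x)=\eta(t)\varphi(x),\qquad \eta(t)=\mathcal K_k\big(v(k)\big)(t-k)\quad(k\le t\le k+1),$$

*has a global weak solution. Every weak solution satisfies, for all $\lambda>0$, $0<\theta<1/2$ and $j\ge0$,*

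$$\|v(k)\|\le C_\lambda e^{-\lambda k}\|v_0\|\qquad(k=0,1,\dots),\tag{2}$$

$$\|v(t)\|+|\eta^{(j)}(t)|\le C_{\lambda,\theta,j}\,e^{-\lambda t}\|v_0\|^\theta\qquad(t\ge0).\tag{3}$$

*The map $\mathcal K_k$ uses $\hat u$ only on $(k,k+1)$. If also $|\nabla\hat u|\le R$ and $\|v_0\|_V$ is small, then the solution is unique and strong, and (2), (3) hold with $V$ norms.*

The actuator, the feedback law and the radius $\varepsilon_0$ are all independent of $\lambda$.

If one keeps a linear feedback, the same tools give the following result, which contains the main theorem of [BRS].

**Theorem 2 (linear feedback).** *For all $\nu,R,\lambda>0$ there are a finite-dimensional space $\mathcal E\subset C_c^\infty(\omega;\mathbb R^3)$ and $\varepsilon_\lambda>0$ with the following property. For every reference solution of size $R$ there is a norm-continuous family of linear operators $K(t):H\to\mathcal E$, with $\|K(t)\|\le C_\lambda$, such that every weak solution of (1) with $\zeta=K(t)v$ and $\|v_0\|\le\varepsilon_\lambda$ satisfies*

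$$\|v(t)\|\le C_\lambda e^{-\lambda t}\|v_0\|.$$

*If also $|\nabla\hat u|\le R$ and $\|v_0\|_V$ is small, then the solution is unique and strong, and the estimate holds with $V$ norms.*

The next statement shows that the nonlinearity of the feedback and the threshold $1/2$ in Theorem 1 are unavoidable, for any fixed finite number of actuators.

**Proposition 3 (sharpness).** *Let $\Omega$ be a ball, $\hat u=0$, and let $\mathcal E\subset L^2(\Omega;\mathbb R^3)$ have dimension $M<\infty$. There is $\lambda_0=\lambda_0(M,\nu,\Omega)$ such that, for $\lambda>\lambda_0$ and $\theta>1/2$, one cannot assign to every small $v_0\in V$ an $\mathcal E$-valued control and a weak solution satisfying either of the following:*

1. *$\|v(t)\|\le Ce^{-\lambda t}\|v_0\|_V^\theta$ for all $t\ge0$;*
2. *$\|v(k)\|\le Ce^{-\lambda k}\|v_0\|_V$ and $\|\zeta\|_{L^1(0,k;L^2)}\le C_k\|v_0\|_V^\theta$ for all $k$.*

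We do not know whether Theorem 1 holds with $\theta=1/2$, with a smooth actuator, or with an unsampled feedback.

### 1.4. Method

The actuator is a steady Euler flow made of small disjoint vortices, arranged in clusters of very different scales. We shake it at the viscous frequency of the $n$-th cluster. Larger vortices keep their shape, so their quadratic self-interaction is a pressure gradient. Smaller vortices are negligible. Viscosity deforms the $n$-th cluster, which therefore produces an anisotropic Reynolds stress. In this way the frequency of one scalar input selects the position and orientation of a point stress. These stresses suffice for control, by unique continuation. Finally, we choose the envelope of each pulse so that its linear effect, which would otherwise dominate, is almost entirely dissipated.

Several ingredients have precedents.

- Generating new directions by fast oscillations is the idea of Agrachev and Sarychev [AS].
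- Power series expansions were used for controllability in [CC] and for stabilization in [CRX]. Beauchard and Marbach [BM] recovered infinitely many directions at second order from one input, for a heat equation with a specially designed nonlinearity.
- The vortices are Gavrilov's [G]. Multiscale superpositions of them appear in [CLV].
- The linear effect is removed by iterating the Foiaş–Prodi argument of [BRS].

## 2. Linear estimates

After a translation and dilation in $x$, which change $\nu$ and $R$ by fixed factors, we assume $\{|x|\le2\}\subset\omega$. We work on the time interval $[0,1]$, where $\hat u$ may be any measurable field with $|\hat u|\le R$. **All constants and all $o(\cdot)$ terms are uniform in $\hat u$.**

Put $X=L^2(3/4,1;H)$. Elements of $X$ are extended by zero to $(0,1)$, and $\|v\|_X$ denotes the norm of the restriction of $v$.

The energy inequality and Gronwall's lemma give

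$$\sup_{[s,1]}\|v\|+\|v\|_{L^2(s,1;V)}\le C\big(\|v(s)\|+\|\zeta\|_{L^1(s,1;L^2)}\big)\tag{4}$$

for $s=0$ and almost every $s$. For the linearized equation this holds for every $s$. If $\zeta=0$ on $(3/4,1)$, averaging over $s\in(3/4,7/8)$ gives

$$\|v(1)\|+\|v\|_{L^2(7/8,1;V)}\le C_0\|v\|_X.\tag{5}$$

The adjoint operator is $\mathcal L^*q=\nu Aq-2\Pi((Dq)\hat u)$. Its second term is bounded from $V$ to $H$. For $g\in L^2(0,1;H)$, let $q_g$ solve

$$-q'+\mathcal L^*q=g,\qquad q(1)=0.$$

Multiplication by $Aq$ shows that the norms of $q_g$ in $C([0,1];V)$, $L^2(0,1;H^2)$ and $H^1(0,1;H)$ are at most $C\|g\|_{L^2(0,1;H)}$.

If $y\in L^2(0,1;V)$ solves $y'+\mathcal Ly=f\in L^1(0,1;V')$ with $y(0)\in H$, then

$$\int_0^1(y,g)=(y(0),q_g(0))+\int_0^1\langle f,q_g\rangle .\tag{6}$$

In particular,

$$\|y\|_{L^2(0,1;H)}\le C\big(\|y(0)\|+\|f\|_{L^1(0,1;V')}\big).\tag{7}$$

Let $U(t,s)$ be the evolution operator of $y'+\mathcal Ly=0$. The usual $H\to V$ smoothing estimate for the adjoint equation gives, by duality,

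$$\|U(t,s)y\|\le C(t-s)^{-1/2}\|y\|_{V'}.\tag{8}$$

**Lemma 4.** *For $g$ in the unit ball of $X$, the functions $q_g$ and $\nabla q_g$ are uniformly bounded and equicontinuous on $[0,1/2]\times\overline\Omega$.*

*Any sequence of such solutions, with varying $\hat u$ and $g$, has a subsequence converging uniformly on this set, together with its spatial gradients, to a field $q$. With $I=(0,1/2)$, the limit satisfies*

$$q\in L^2(I;H^2\cap V)\cap H^1(I;H),\qquad q_t+\nu\Delta q+2(Dq)\hat u=\nabla\pi\tag{9}$$

*for some $\pi\in L^2(I;H^1)$ and some field $\hat u$ with $|\hat u|\le R$.*

*Proof.* We use two standard facts. The Stokes system with zero initial and boundary data and right-hand side in $L^p_{t,x}$, $1<p<\infty$, has its solution bounded in $W^{2,1}_p$ [So]. Also, $q\in W^{2,1}_p$ implies $\nabla q\in L^{5p/(5-p)}$ if $p<5$, and Hölder continuity of $q$ and $\nabla q$ if $p>5$ [LSU, Lemma II.3.3].

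On $(0,3/4)$, $q_g$ solves the backward Stokes system with a right-hand side bounded by $2R|\nabla q_g|$. Using two successive cutoffs in time, we improve the $W^{2,1}_2$ bound to a $W^{2,1}_{10/3}$ bound on $(0,5/8)$, and then to a $W^{2,1}_{10}$ bound on $(0,1/2)$. This proves the first claim.

For the second, use the Arzelà–Ascoli theorem and weak-$*$ compactness of the coefficients. The product $(Dq)\hat u$ passes to the limit because the gradients converge uniformly. ∎

Define $S:H\to X$ and, for matrix fields $\Xi\in L^1(0,1;L^2)$, an element $\mathcal T\Xi\in X$ by

$$(Sy,g)_X=(y,q_g(0)),\qquad(\mathcal T\Xi,g)_X=\int_0^1\!\!\int_\Omega\Xi:Dq_g .$$

Then $\|S\|\le C$, and Lemma 4 gives

$$\|\mathcal T\Xi\|_X\le C\big(\|\Xi\|_{L^1((0,1/2)\times\Omega)}+\|\Xi\|_{L^1(1/2,1;L^2)}\big)\le C'\|\Xi\|_{L^1(0,1;L^2)}.\tag{10}$$

## 3. Unique continuation

The first lemma is a form of the theorem of Fabre and Lebeau [FL, F]. We include the argument for the form we need.

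**Lemma 5.** *Let $I$ be an open interval, $q\in L^2(I;H^2(\Omega))\cap H^1(I;L^2(\Omega))$ and $\pi\in L^2(I;H^1(\Omega))$. Suppose that*

$$\operatorname{div}q=0,\qquad|q_t+\nu\Delta q-\nabla\pi|\le M|\nabla q|$$

*for a constant $M$. If $q$ vanishes on $I\times B$ for some ball $B\subset\Omega$, then $q=0$ on $I\times\Omega$. No boundary condition is required.*

*Proof.* By a chain of balls, it suffices to propagate vanishing from $B(x_0,\rho)$ to $B(x_0,3\rho/2)$ when $\rho$ is small and $B(x_0,2\rho)\subset\Omega$. After parabolic rescaling we may assume that $x_0=0$, $\rho=\nu=1$, and $M$ is as small as we wish. Subtracting a function of time, we may also assume $\pi=0$ for $|x|<1$.

Let $\psi(s)=e^{\beta(4-s^2)}$, with $\beta$ large and fixed. Let $\|\cdot\|_\tau$ be the $L^2$ norm after multiplication by $e^{\tau\psi(|x|)}$. The following standard Carleman estimates hold for large $\tau$ and compactly supported functions whose spatial support lies in $\{1/2<|x|<2\}$:

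$$\tau^3\|z\|_\tau^2+\tau\|\nabla z\|_\tau^2\le C\|z_t+\Delta z\|_\tau^2,$$

$$\|\nabla p\|_\tau^2\le C\tau\big(\|f_1\|_\tau^2+\|f_0\|_\tau^2\big)\quad\text{if }\Delta p=\operatorname{div}f_1+f_0 .$$

See [Y] for the parabolic estimate and [FL, IP] for the elliptic one.

Both estimates remain true with $\psi$ replaced by $\Phi=\psi(|x|)-\kappa(t-t_0)^2$, with $C$ independent of $\kappa$, once $\tau$ is large enough. For the first, the extra term is $O(\tau^2)\|z\|_\tau^2$ and is absorbed. The second is applied at each time. From now on $\|\cdot\|_\tau$ is the space-time norm with weight $e^{\tau\Phi}$.

Fix $t_0\in I$. Choose $\chi\in C_c^\infty(I\times B(0,2))$ equal to $1$ for $|t-t_0|\le d$, $|x|\le3/2$, and take $\kappa=\psi(1)/d^2$. Every term containing a derivative of $\chi$ below is supported where $\Phi\le\psi(3/2)$. Its squared weighted norm is therefore bounded by $\mathcal R=C_{q,\pi,\chi}\,e^{2\tau\psi(3/2)}$.

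Put $f=q_t+\Delta q-\nabla\pi$, so that $\Delta\pi=-\operatorname{div}f$. Up to terms containing derivatives of $\chi$,

$$\Delta(\chi\pi)=-\operatorname{div}(\chi f),\qquad(\partial_t+\Delta)(\chi q)=\chi f+\nabla(\chi\pi).$$

The two Carleman estimates give

$$\tau\|\nabla(\chi q)\|_\tau^2\le C\tau\big(\|\chi f\|_\tau^2+\mathcal R\big)\le C_1\tau\big(M^2\|\nabla(\chi q)\|_\tau^2+\mathcal R\big),$$

where $C_1$ is an absolute constant. Take $C_1M^2\le1/2$ and let $\tau\to\infty$. Then $\nabla(\chi q)=0$ on the open set $\{\Phi>\psi(3/2)\}$, which contains $\{t_0\}\times B(0,3/2)$. Since $t_0$ is arbitrary, $\nabla q=0$ on $I\times B(0,3/2)$, and hence $q=0$ there. ∎

We need a version in which only $Dq$ vanishes, and only on a nowhere dense set. Construct a Cantor set $\mathcal C\subset[1,2]$ by removing, at stage $n\ge1$, the central open interval of length $4^{-n}$ from each remaining interval. It has measure $1/2$. Put

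$$\Theta=\{x\in\mathbb R^3:|x|\in\mathcal C\}.$$

**Lemma 6.** *If $q$ satisfies (9) on an open interval $I$ and $Dq=0$ on $I\times\Theta$, then $q=0$ on $I\times\Omega$.*

*Proof.* The gradient of an $H^1$ function vanishes almost everywhere on its zero set. Since

$$\partial_j\partial_kq_i=\partial_j(Dq)_{ik}+\partial_k(Dq)_{ij}-\partial_i(Dq)_{jk},$$

we have $\nabla^2q=0$ almost everywhere on $I\times\Theta$. By (9), $q_t=\nabla\pi$ there as well.

Slicing in polar coordinates, choose $\rho\in\mathcal C$ such that these identities hold almost everywhere on $I\times\Sigma$, where $\Sigma=\{|x|=\rho\}$. We also require that the restrictions to $\Sigma$ agree with the traces, and commute with tangential derivatives of $q,\nabla q,\pi$ and with the time derivative of $q$. Almost every $\rho\in\mathcal C$ has these properties.

On $\Sigma$, the matrix $\nabla q(t,\cdot)$ is then constant and skew-symmetric. Hence $q=b(t)+J(t)x$ and $\nabla q=J(t)$ on $\Sigma$, with $b,J\in H^1(I)$ and $J^T=-J$. The identity $q_t=\nabla\pi$ gives

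$$\nabla_\Sigma(\pi-b'\cdot x)=J'x .$$

The rotation field $J'x$ is tangent and divergence-free on $\Sigma$, so it is orthogonal to all tangential gradients. Thus $J'=0$, and $\pi=b'\cdot x+c(t)$ on $\Sigma$.

Define

$$(\tilde q,\tilde\pi)=\begin{cases}(q-b-Jx,\ \pi-b'\cdot x-c),&|x|>\rho,\\ (0,0),&|x|\le\rho.\end{cases}$$

The traces of $\tilde q$, $\nabla\tilde q$ and $\tilde\pi$ on $\Sigma$ vanish. So this pair has the regularity required in Lemma 5 and solves the equation in (9). Lemma 5 gives $\tilde q=0$.

The rigid motion $b+Jx$ therefore vanishes on $\partial\Omega$, so it is zero. Hence $q=0$ for $|x|>\rho$, and Lemma 5 gives $q=0$. ∎

## 4. The actuator

Call a real field $G\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ a *vortex* if $\operatorname{div}G=0$ and $\operatorname{div}(G\otimes G)$ is a gradient. Gavrilov [G] proved that a nonzero vortex exists. The class of vortices is invariant under translations, rotations, dilations, scalar multiples, and sums with disjoint supports.

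If a vortex is supported in an open ball, its pressure can be taken compactly supported in that ball. Therefore

$$\int G\otimes G:Dq=0\tag{11}$$

for every divergence-free $H^1$ field $q$ on the ball.

**Lemma 7.** *There are a vortex $G$ supported in $B(0,1)$ and a number $\Lambda>0$ such that, for the complex Schwartz field $Z=(1+i\Delta/\Lambda)^{-1}G$, the symmetric matrix*

$$E=\operatorname{Re}\int_{\mathbb R^3}Z\otimes\overline Z$$

*is not a multiple of the identity.*

*Proof.* By dilation we may ignore the condition on the support. Let $G_0\ne0$ be a vortex supported in $B(0,1)$. Let $N(\xi)$ be the trace-free part of

$$\tfrac12\big(\widehat G_0(\xi)\otimes\widehat G_0(-\xi)+\widehat G_0(-\xi)\otimes\widehat G_0(\xi)\big).$$

The function $N$ is even and entire on $\mathbb C^3$. For real $\xi$, the displayed matrix annihilates $\xi$ and has trace $|\widehat G_0(\xi)|^2$. Hence $N\not\equiv0$.

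Let $P_\Lambda$ be the inverse Fourier transform of $\Lambda^2N(\xi)/(\Lambda^2+|\xi|^4)$. For $|y|>2$, both fields $G_0\pm G_0(\cdot-y)$ are vortices. By Plancherel's theorem, the trace-free parts of their matrices $E$ are $2P_\Lambda(0)\pm2P_\Lambda(y)$.

If the lemma were false, every $P_\Lambda$ would have compact support. Then $\widehat P_\Lambda$ would be entire, and

$$\Lambda^2N(z)=\big(\Lambda^2+(z\cdot z)^2\big)\widehat P_\Lambda(z),\qquad z\in\mathbb C^3 .$$

For real $\xi\ne0$, take $z=e^{i\pi/4}\xi$ and $\Lambda=|\xi|^2$. This gives $N(e^{i\pi/4}\xi)=0$ for all such $\xi$. Thus $N\equiv0$, a contradiction. ∎

Fix $G,\Lambda,Z,E$ as in Lemma 7.

**Parameters.** Let $z_0,z_1,\dots$ be dense in

$$\mathcal P=[0,1/8]\times\Theta\times SO(3).$$

For $n\ge1$ put $p_n=(t_n,x_n,Q_n)=z_j$, where $2^j$ is the largest power of $2$ dividing $n$. Thus $z_j$ occurs among any $2^{j+1}$ consecutive terms of $(p_n)$.

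**Locations.** Consider the interval containing $|x_n|$ just before stage $n$ of the construction of $\mathcal C$, and let $\rho_n$ be its midpoint. Put

$$O_n=B\big(\rho_nx_n/|x_n|,\ 4^{-n}/2\big).$$

Then $O_n\subset B(x_n,2^{1-n})$. The values of $|x|$ on $O_n$ lie in a gap removed at stage $n$. Hence the balls $O_n$ are pairwise disjoint and contained in $B(0,2)$.

**Scales.** Let $r_n=2^{-100^n}$, so that $r_{n+1}=r_n^{100}$. Let $Y_n$ be the set of centres of a maximal family of disjoint balls of radius $r_n^{0.99}$ in $O_n$. Define

$$(\mathcal D_nf)(x)=r_n^{1/5}\sum_{y\in Y_n}Q_nf\Big(\frac{Q_n^T(x-y)}{r_n}\Big),\qquad\varphi_n=\mathcal D_nG,\qquad\varphi=\sum_{n\ge1}\varphi_n .$$

The individual vortices lie in disjoint balls and have uniformly bounded $C^{1/5}$ norms. So $\varphi\in C^{1/5}$ is divergence-free and compactly supported in $\omega$. Its construction does not involve $\nu$, $R$ or $\hat u$.

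Put $\gamma_n=r_n^{17/5}\,\#Y_n$. If $f$ is supported in $B(0,r_n^{-0.01})$, then $\|\mathcal D_nf\|^2=\gamma_n\|f\|^2$. Since $\#Y_n$ is comparable to $64^{-n}r_n^{-2.97}$, we have

$$c\,r_n^{0.44}\le\gamma_n\le Cr_n^{0.4}.\tag{12}$$

The sums $\varphi_{<n}=\sum_{k<n}\varphi_k$ and $\varphi_{>n}=\sum_{k>n}\varphi_k$ satisfy

$$\|\nabla\varphi_{<n}\|\le Cr_n^{-0.01},\qquad\|\varphi_{>n}\|\le Cr_n^{20}.\tag{13}$$

For $p=(t,x,Q)\in\mathcal P$, define $F(p)\in X$ by

$$(F(p),g)_X=QEQ^T:Dq_g(t,x).$$

This is well defined by Lemma 4. It is the response to a point stress. The next lemma shows that nonnegative combinations of these responses nearly cancel any free evolution.

**Lemma 8.** *For every $\delta>0$ there is an integer $N$ such that, for every $\hat u$ and every $y\in H$, there are $c_0,\dots,c_N\ge0$ with*

$$\sum_jc_j\le N\|y\|,\qquad\Big\|Sy+\sum_jc_jF(z_j)\Big\|_X\le\delta\|y\|.$$

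*Proof.* Suppose not. Then for each $N$ there are $\hat u_N$ and a unit vector $y_N$ such that the compact convex set

$$\Big\{Sy_N+\sum_{j\le N}c_jF(z_j):\ c_j\ge0,\ \sum c_j\le N\Big\}$$

has distance greater than $\delta$ from $0$. Choose a unit vector $g_N\in X$ whose scalar product with every point of this set exceeds $\delta$. The corresponding adjoint solution $q_N$ satisfies

$$\|q_N(0)\|\ge\delta,\qquad(F(z_j),g_N)_X\ge-C/N\quad(j\le N).$$

Lemma 4 and the density of $(z_j)$ give a solution $q$ of (9) with $\|q(0)\|\ge\delta$ and

$$QEQ^T:Dq(t,x)\ge0\qquad\text{for all }(t,x,Q)\in\mathcal P.$$

The average of this expression over $SO(3)$ is $\frac13\operatorname{tr}E\,\operatorname{div}q=0$. So the expression vanishes for every $Q$.

Diagonalize $E$ and $Dq(t,x)$, with eigenvalues $e_i$ and $d_k$. Permuting the axes gives $(e_i-e_j)(d_k-d_l)=0$ for all indices. Since $E$ is not scalar, $Dq(t,x)$ is scalar. Being trace-free, it is zero.

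By Lemma 6, $q=0$ on $(0,1/8)\times\Omega$. This contradicts $\|q(0)\|\ge\delta$. ∎

## 5. Producing point stresses with one input

**Proposition 9.** *For every $\hat u$ there are real functions $\eta_n\in C_c^\infty(0,1/4)$ such that the solutions of*

$$w_n'+\mathcal Lw_n=\eta_n\varphi,\qquad w_n(0)=0,$$

*satisfy*

$$\|\eta_n^{(j)}\|_\infty\le C_jr_n^{-3-2j},\tag{14}$$

$$\|w_n\|_{L^2(1/2,1;V)}\le C\exp(-r_n^{-1/20}),\tag{15}$$

$$\|\mathcal T(w_n\otimes w_n)-F(p_n)\|_X\to0\quad(n\to\infty),\tag{16}$$

$$\|\mathcal T(w_k\otimes w_n)\|_X\le Cr_n^{1/5}\quad(k<n).\tag{17}$$

*The convergence in (16) is uniform in $\hat u$.*

*Proof.* Write $r=r_n$, $\sigma=\nu\Lambda r^{-2}$ and $m=\lfloor r^{-1/15}\rfloor$.

**Step 1: the pulse.** Divide $(t_n,t_n+r)$ into $m^3+1$ equal intervals. Put a rescaled copy of a fixed smooth real bump in each. For $a$ in the real span of these bumps, set

$$b(t)=a(t)\cos\sigma t,$$

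and let $w$ solve $w'+\mathcal Lw=b'\varphi$, $w(0)=0$.

Let $\Pi_N$ be the projection onto the first $N$ Stokes eigenfunctions, and let $s_l=\frac14+\frac l{4m}$. The conditions

$$\Pi_{m^2}w(s_l)=0,\qquad l=0,\dots,m-1,\tag{18}$$

are $m^3$ homogeneous linear equations for $a$. Choose a solution with $\|a\|_{L^2}=1$.

The bumps have disjoint supports, and their intervals have length at least $r^{6/5}/2$. Hence

$$\|a\|_{L^1}\le r^{1/2},\quad\|a'\|_{L^2}\le Cr^{-6/5},\quad\|a'\|_{L^1}\le Cr^{-7/10},\quad\|a^{(j)}\|_\infty\le C_jr^{-3/5-6j/5}.\tag{19}$$

Set

$$\eta_n=(2/\gamma_n)^{1/2}\,b',\qquad w_n=(2/\gamma_n)^{1/2}\,w .$$

Since $\gamma_n^{-1/2}\le Cr^{-0.22}$, estimate (14) follows from (19).

**Step 2: decay of the linear response.** The Stokes eigenvalues satisfy $\alpha_N\ge cN^{2/3}$, by min–max comparison with the Dirichlet Laplacian. So (18) gives $\|w(s_l)\|_{V'}\le Cm^{-2/3}\|w(s_l)\|$. By (8),

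$$\|w(s_{l+1})\|\le Cm^{-1/6}\|w(s_l)\|\le e^{-1}\|w(s_l)\|$$

for large $n$. Thus $\|w_n(1/2)\|\le Cr^{-3}e^{-m}$, and (4) gives (15). The finitely many remaining $n$ are absorbed in the constant.

**Step 3: an approximate solution.** By the Poincaré lemma with compact supports, $G=\operatorname{curl}\Psi$ with $\Psi\in C_c^\infty(B(0,1))$. Fix $\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$. Put

$$\Psi_n=\chi(r^{0.01}\,\cdot)\,(1+i\Delta/\Lambda)^{-1}\Psi,\qquad Z_n=\operatorname{curl}\Psi_n,\qquad W_n=\mathcal D_nZ_n .$$

The field $(1+i\Delta/\Lambda)^{-1}\Psi$ is Schwartz, so $\|Z_n-Z\|_{H^2}=O(r^k)$ for every $k$. The field $W_n$ is smooth, divergence-free and supported in $O_n$. By the choice of $\sigma$,

$$(1+i\nu\Delta/\sigma)W_n-\varphi_n=\mathcal D_n\big[(1+i\Delta/\Lambda)Z_n-G\big]=O(r^{10})\quad\text{in }L^2.\tag{20}$$

Also $W_n-\varphi_n=r\operatorname{curl}\mathcal D_n(\Psi_n-\Psi)$. Therefore

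$$\|W_n\|^2\le C\gamma_n,\qquad\|W_n-\varphi_n\|_{V'}\le Cr\gamma_n^{1/2}\le Cr^{6/5}.\tag{21}$$

Define

$$w^0=b\,\varphi_{<n}+a\operatorname{Re}(e^{i\sigma t}W_n).$$

Then $w^0(0)=0$, $\|w^0\|_{L^2(0,1;H)}\le C$ and $\|w^0\|_{L^1(0,1;H)}\le Cr^{1/2}$.

The residual $(w^0)'+\mathcal Lw^0-b'\varphi$ is the sum of the following five terms. The bounds follow from (13), (19), (20) and (21).

| Term | Bound in $L^1(0,1;V')$ |
|---|---|
| $(\mathcal L-\nu A)w^0$ | $Cr^{1/2}$ |
| $-\nu b\,\Delta\varphi_{<n}$ | $Cr^{1/2}r^{-0.01}$ |
| $a'\operatorname{Re}\big(e^{i\sigma t}(W_n-\varphi_n)\big)$ | $Cr^{-7/10}r^{6/5}$ |
| $a\operatorname{Re}\big(i\sigma e^{i\sigma t}[(1+i\nu\Delta/\sigma)W_n-\varphi_n]\big)$ | $Cr^{8}$ |
| $-b'\varphi_{>n}$ | $Cr^{17}$ |

By (7),

$$\|w-w^0\|_{L^2(0,1;H)}\le Cr^{0.49}.\tag{22}$$

**Step 4: the quadratic response.** Let $\|g\|_X\le1$. By (10) and (15), times $t>1/2$ contribute $o(1)$ to $(\mathcal T(w_n\otimes w_n),g)_X$. On $(0,1/2)$, replacing $w$ by $w^0$ causes an error of at most $Cr^{0.49}/\gamma_n\le Cr^{0.05}$, by (12), (22) and Lemma 4.

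The fields $\varphi_{<n}$ and $W_n$ have disjoint supports, and $\varphi_{<n}\otimes\varphi_{<n}$ contributes exactly zero by (11). Thus

$$(\mathcal T(w_n\otimes w_n),g)_X=\frac2{\gamma_n}\iint a^2\operatorname{Re}(e^{i\sigma t}W_n)\otimes\operatorname{Re}(e^{i\sigma t}W_n):Dq_g+o(1).$$

The integrand is supported in $(t_n,t_n+r)\times B(x_n,2^{1-n})$. By equicontinuity and (21), we may replace $Dq_g$ by $Dq_g(t_n,x_n)$, with a further error $o(1)$. Next,

$$2\operatorname{Re}(e^{i\sigma t}W_n)\otimes\operatorname{Re}(e^{i\sigma t}W_n)=\operatorname{Re}(W_n\otimes\overline{W_n})+\operatorname{Re}(e^{2i\sigma t}W_n\otimes W_n).$$

The last term contributes $o(1)$, because $|\int a^2e^{2i\sigma t}dt|\le\|a'\|_{L^2}/\sigma\le Cr^{4/5}$. Finally,

$$\gamma_n^{-1}\operatorname{Re}\int W_n\otimes\overline{W_n}=Q_n\Big(\operatorname{Re}\int Z_n\otimes\overline{Z_n}\Big)Q_n^T=Q_nEQ_n^T+o(1).$$

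All errors are uniform in $g$ and $\hat u$. This proves (16).

**Step 5: interactions.** By (12) and (22), $\|w_n\|_{L^1(0,1;H)}\le Cr^{0.27}$. For $k<n$, (4) and (14) give

$$\|w_k\|_{L^\infty(0,1;H)}+\|w_k\|_{L^2(0,1;V)}\le Cr_k^{-3}\le Cr^{-0.03}.$$

Using (10), (15) and $V\subset L^4$, we obtain

$$\|\mathcal T(w_k\otimes w_n)\|_X\le Cr^{-0.03}\big(r^{0.27}+\exp(-r^{-1/20})\big)\le Cr^{1/5}.$$

This proves (17). ∎

## 6. Proof of Theorem 1 in $L^2$

**The feedback law.** Let $y\in H$ with $0<\varepsilon=\|y\|\le e^{-1}$, and put $\ell=\log(1/\varepsilon)$. Fix a continuous function $\vartheta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set

$$\beta_n=\vartheta(r_n^{-1}\ell^{-20})\,\vartheta(r_ne^{\sqrt\ell}).$$

Call $n$ *active* if $\beta_n>0$. Active indices satisfy

$$\ell^{20}<r_n^{-1}<e^{\sqrt\ell},\tag{23}$$

so there are at most $\ell$ of them. We have $\beta_n=1$ whenever

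$$\log(2\ell^{20})\le100^n\log2\le\sqrt\ell-\log2.$$

These indices form a block of consecutive integers. Both its length and its first element tend to infinity as $\varepsilon\to0$.

Put $F_n=\mathcal T(w_n\otimes w_n)$. Let $(d_n)$ be the unique minimizer, over sequences with $d_n\ge0$, of

$$\mathcal J(d)=\Big\|Sy+\sum_n\beta_nd_nF_n\Big\|_X^2+\ell^{-2}\sum_nd_n^2 .$$

Inactive coordinates of the minimizer vanish, so this is a finite-dimensional strictly convex problem. Define

$$A_n=(\beta_nd_n)^{1/2},\qquad\mathcal K_0(y)=\eta=\sum_nA_n\eta_n,\qquad\mathcal K_0(0)=0 .$$

**Size and continuity.** Since $\mathcal J(d)\le\mathcal J(0)\le C\varepsilon^2$, we have $d_n\le C\ell\varepsilon$. Hence

$$\sum_nA_n\le C\ell^{3/2}\varepsilon^{1/2}.\tag{24}$$

By (14) and (23), for every $\theta<1/2$,

$$\|\eta^{(j)}\|_\infty\le C_j\ell^{3/2}e^{(3+2j)\sqrt\ell}\varepsilon^{1/2}\le C_{j,\theta}\,\varepsilon^\theta.\tag{25}$$

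Near any $y\ne0$, only finitely many indices are involved, and $\mathcal J$ is a uniformly convex quadratic function with coefficients continuous in $y$. So its minimizer, and hence $\mathcal K_0$, is continuous there. Continuity at $0$ follows from (25).

**The minimum is $o(\varepsilon^2)$.** Fix $\delta>0$, and take $N$ and $c_0,\dots,c_N$ from Lemma 8. For small $\varepsilon$, the block above contains distinct indices $n_0,\dots,n_N$ with $p_{n_j}=z_j$. Test $\mathcal J$ with $d_{n_j}=c_j$ and all other coordinates zero. By (16),

$$\min\mathcal J\le\big(\delta+N\,o(1)\big)^2\varepsilon^2+\ell^{-2}N^2\varepsilon^2 .$$

Since $\delta$ is arbitrary, the minimizer satisfies

$$\Big\|Sy+\sum_nA_n^2F_n\Big\|_X=o(\varepsilon),\tag{26}$$

uniformly in $\hat u$ and in $y$ with $\|y\|=\varepsilon$.

**One step of the nonlinear system.** Let $v$ be any weak solution on $[0,1]$ with $v(0)=y$ and $\zeta=\eta\varphi$. Let $w=\sum A_nw_n$. By (6), the following identity holds in $X$:

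$$v=\Big(Sy+\sum_nA_n^2F_n\Big)+w+2\sum_{k<n}A_kA_n\mathcal T(w_k\otimes w_n)+\mathcal T(v\otimes v-w\otimes w).\tag{27}$$

The first term is $o(\varepsilon)$ by (26). By (15), (23) and (24), the second has norm at most $C\ell^{3/2}\varepsilon^{1/2}e^{-\ell}=o(\varepsilon)$. By (17), (23) and (24), the third has norm at most $C\ell^3\varepsilon\cdot\ell^{-4}=o(\varepsilon)$.

For the last term, put $\mu=\varepsilon^{0.48}$. By (4) and (25), $v$ and $w$ are $O(\mu)$ in $L^2(0,1;V)$, hence in $L^2(0,1;L^4)$. Their difference solves the linear equation with initial value $y$ and source $-B(v)$. So (7) gives

$$\|v-w\|_{L^2(0,1;H)}\le C(\varepsilon+\mu^2)\le C\mu^2.$$

The inequality $\|z\|_{L^4}\le C\|z\|^{1/4}\|\nabla z\|^{3/4}$ now yields $\|v-w\|_{L^2(0,1;L^4)}\le C\mu^{5/4}$. By (10), the last term of (27) has norm at most $C\mu^{9/4}=C\varepsilon^{1.08}$.

Thus $\|v\|_X=o(\varepsilon)$. By (4), (5) and (25), there is a nondecreasing function $\delta_*$, independent of $\hat u$ and with $\delta_*(0+)=0$, such that

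$$\|v(1)\|\le\delta_*(\|y\|)\,\|y\|,\qquad\sup_{[0,1]}\|v\|\le C_\theta\|y\|^\theta.\tag{28}$$

If $y=0$, then $v=0$ by (4).

**Iteration.** Define $\mathcal K_k$ in the same way from $\hat u(k+\cdot)$. Choose $\varepsilon_0\le e^{-1}$ with $\delta_*(\varepsilon_0)\le1/2$. For $\|v_0\|\le\varepsilon_0$, induction gives $\|v(k)\|\le2^{-k}\varepsilon_0$. So the feedback is defined at every step, and solutions continue globally. Moreover,

$$\|v(k)\|\le\|v_0\|\prod_{l<k}\delta_*(2^{-l}\varepsilon_0).$$

The factors tend to zero, which proves (2) for every $\lambda$. Combining (2) at rate $\lambda/\theta$ with (25) and (28) proves (3). ∎

## 7. Proof of Theorem 2 in $L^2$

We prove a weak observability inequality, in the sense of [TWX], and then use an explicit Gramian feedback.

Choose $\psi_1,\psi_2,\ldots\in C_c^\infty(\omega;\mathbb R^3)$ with dense span in $L^2(\omega;\mathbb R^3)$. Put $P_My=\sum_{j\le M}(y,\psi_j)\psi_j$. For $0\le t\le1/2$, define $S_t:H\to X$ by $S_t^*g=q_g(t)$. Then $S_0=S$, and $t\mapsto S_t$ is norm-continuous by the $H^1(0,1;H)$ bound on $q_g$. Define nonnegative operators on $X$ by

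$$\Gamma_t=\int_t^{1/2}\sin(2\pi s)\,S_s\Pi P_MS_s^*\,ds .$$

For every $\delta>0$ there is $M$, independent of $\hat u$, such that

$$\|S^*g\|^2\le\delta^2\|g\|_X^2+M(\Gamma_0g,g)_X\qquad(g\in X).\tag{29}$$

Indeed, otherwise there would be adjoint solutions $q_M$, with sources of unit norm in $X$, satisfying

$$\|q_M(0)\|\ge\delta,\qquad\int_0^{1/2}\sin(2\pi s)\sum_{j\le M}(q_M(s),\psi_j)^2\,ds\le C/M .$$

The limit given by Lemma 4 would vanish on $(0,1/2)\times\omega$ and have $q(0)\ne0$. This contradicts Lemma 5.

Put $\kappa=\delta^2/M$ and $\mathcal E=\operatorname{span}(\psi_1,\dots,\psi_M)$. Inequality (29) says that $SS^*\le M(\kappa+\Gamma_0)$. Hence $\|(\kappa+\Gamma_0)^{-1/2}S\|\le M^{1/2}$, and so

$$\|\kappa(\kappa+\Gamma_0)^{-1}S\|\le\delta.\tag{30}$$

Define

$$K(t)=-\sin(2\pi t)\,P_MS_t^*(\kappa+\Gamma_t)^{-1}S_t\qquad(0\le t\le1/2),$$

and $K(t)=0$ on $[1/2,1]$. This family is norm-continuous, bounded by $C_\delta$, and zero at $t=0$ and $t=1$.

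Let $v$ be a weak solution with $\zeta=Kv$ and $\|v_0\|=\varepsilon$. By the energy inequality, $v$ is $O_\delta(\varepsilon)$ in $L^\infty(0,1;H)\cap L^2(0,1;V)$. Put $z(t)=S_tv(t)$. Testing (1) with $q_g$ and using Lemma 4 gives

$$z'=\Gamma_t'(\kappa+\Gamma_t)^{-1}z+f,\qquad\|f(t)\|_X\le C\|v(t)\|^2\qquad(0<t<1/2).$$

Therefore $\big((\kappa+\Gamma_t)^{-1}z\big)'=(\kappa+\Gamma_t)^{-1}f$. Since $\Gamma_{1/2}=0$,

$$z(1/2)=\kappa(\kappa+\Gamma_0)^{-1}Sv_0+O_\delta(\varepsilon^2).$$

In $X$ we have $v=z(1/2)+\mathcal T(\mathbf 1_{t>1/2}\,v\otimes v)$. By (5), (10) and (30),

$$\|v(1)\|\le C_0\|v\|_X\le C_0\delta\varepsilon+C_\delta\varepsilon^2,$$

where $C_0$ is independent of $\delta$. Take $\delta=e^{-\lambda}/(2C_0)$, and then take $\varepsilon_\lambda$ small. This gives $\|v(1)\|\le e^{-\lambda}\|v_0\|$. Repeating the construction on each unit interval proves the claim. ∎

## 8. Strong solutions and sharpness

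**The $V$ estimates in Theorems 1 and 2.** Assume also $|\nabla\hat u|\le R$. Since $\hat u$ is divergence-free, $\mathcal L-\nu A$ is then bounded from $V$ to $H$.

We use the standard small-data theory and weak–strong uniqueness [T]. If $\|v(k)\|_V+\|\zeta\|_{L^2(k,k+1;L^2)}$ is small enough, the weak solution is strong on $[k,k+1]$, and

$$\sup_{[s,k+1]}\|v\|_V\le C\big(\|v(s)\|_V+\|\zeta\|_{L^2(s,k+1;L^2)}\big),\qquad k\le s\le k+1.\tag{31}$$

In both theorems, $\zeta=0$ on $(k+3/4,k+1)$, and we proved that $\|v(k+\cdot)\|_X\le C\|v(k)\|$. Averaging (31) over $s\in(k+7/8,k+1)$ and using (5) gives

$$\|v(k+1)\|_V\le C\|v(k)\|.\tag{32}$$

If $\|v_0\|_V$ is small, the $L^2$ estimates and (32) preserve the smallness condition for all $k$. The estimates in $V$ then follow from (31), (32) and their $L^2$ versions.

In Theorem 1, uniqueness holds because $v(k)$ determines the force on $[k,k+1]$. In Theorem 2, it follows from the usual energy estimate for the difference of two strong solutions, since $K(t)$ is bounded. This completes the proofs of both theorems. ∎

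**Proof of Proposition 3.** Let $\Omega=B(0,\rho)$. Choose $l\ge1$ with $2l+1>M$, and $\kappa>0$ with $j_l(\kappa\rho)=0$, where $j_l$ is the spherical Bessel function. As $Y$ ranges over the spherical harmonics of degree $l$, the fields

$$x\times\nabla\big(j_l(\kappa|x|)\,Y(x/|x|)\big)$$

form a $(2l+1)$-dimensional space of smooth Stokes eigenfunctions with eigenvalue $\kappa^2$. Choose a unit vector $\phi$ in this space orthogonal to $\mathcal E$. Put $\lambda_0=\nu\kappa^2$ and $v_0=\varepsilon\phi$.

Testing (1) with $\phi$ gives, for any $\mathcal E$-valued control,

$$e^{\lambda_0t}(v(t),\phi)=\varepsilon+\int_0^te^{\lambda_0s}\int_\Omega v\otimes v:D\phi\,dx\,ds .$$

Consequently,

$$\varepsilon\le e^{\lambda_0t}\|v(t)\|+C\int_0^te^{\lambda_0s}\|v(s)\|^2\,ds .$$

In case 1, let $t\to\infty$ to get $\varepsilon\le C\varepsilon^{2\theta}$.

In case 2, fix an integer $t=k$ so large that the first term on the right is at most $\varepsilon/2$. The energy inequality gives $\sup_{[0,k]}\|v\|\le\varepsilon+C_k\varepsilon^\theta$. Hence $\varepsilon\le C_k(\varepsilon^2+\varepsilon^{2\theta})$.

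Since $\theta>1/2$, both conclusions fail for small $\varepsilon$. ∎
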